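\documentclass[twoside]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\fD}{\mathfrak D}
\newcommand{\bD}{\mathbf D}
\newcommand{\rr}{\mathsf r}
\newcommand{\sr}{\mathsf s}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sign}{sign}
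\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\erf}{erf}

\begin{document}

\title{Homotopy invariance of the rho invariant\\ of measured foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the rho invariant of the leafwise signature operator on a compact
foliated space with a holonomy invariant transverse measure. We prove that it is
a leafwise homotopy invariant whenever almost every leaf has torsion-free
fundamental group. Benameur and Piazza conjectured this under the additional
assumption that the maximal Baum--Connes map is bijective; we need no such
assumption. More generally, we compare the eta invariants of any two nested
normal coverings of the leaves which contain the same torsion. The proof
transfers the problem to a finite complex of paths, on which a Gaussian
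smoothing argument provides a substitute for a F{\o}lner function.
\end{abstract}

\tableofcontents

\section*{Introduction and main results}

The eta invariant of the signature operator on a closed oriented manifold of odd
dimension depends on the metric, but its variation is local. The difference of
the eta invariants of two coverings, or of two flat twists of equal rank, is
therefore a diffeomorphism invariant. Such differences are called rho invariants.
They have been studied for:
\begin{itemize}
\item flat unitary bundles on a closed manifold \cite{APS};
\item Galois coverings \cite{CG};
\item foliated bundles $\tilde M\times_\Gamma T$, where $T$ is a compact
$\Gamma$-space with an invariant measure \cite{BP};
\item arbitrary measured foliations, using the eta invariants of Ramachandran
\cite{Ra} and Peri\'c \cite{Pe}.
\end{itemize}

Rho invariants are not homotopy invariant in general. If a closed oriented
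manifold of dimension $4k+3\ge7$ has torsion in its fundamental group, the
Cheeger--Gromov invariant takes infinitely many values on its homotopy type
\cite{CW}. Weinberger \cite{We} and Mathai \cite{Ma} conjectured that torsion is
the only obstacle. After the cases treated in \cite{Ne,Ma}, the published results
derive this from an isomorphism conjecture for the group. They use either the
assembly map in $L$-theory \cite{We,Cha} or the Baum--Connes map for the maximal
$C^*$-algebra \cite{K1,K2,PS,HR,BR2}.

Now let $(V,\cF)$ be a compact foliated space with oriented leaves of odd
dimension and a holonomy invariant transverse measure $\Lambda$. Its rho invariant
$\rho^\Lambda(V,\cF)$ is the measured eta invariant of the universal coverings of
the leaves minus that of the leaves. Benameur and Piazza \cite{BP} proved its
homotopy invariance under three restrictions: $V$ is a foliated bundle with
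torsion-free isotropy groups, the homotopy equivalence comes from an equivariant
fibre homotopy equivalence, and the maximal Baum--Connes map of $T\rtimes\Gamma$
is bijective. They conjectured the same for all measured foliations with
torsion-free monodromy groups, still under the maximal Baum--Connes assumption.
Tools for this programme were developed in \cite{BR1,BM}.

That assumption is a serious restriction. It fails for every infinite group with
property (T), and counterexamples to the reduced conjecture have now been
announced for torsion-free groups \cite{O3}. Three questions thus arise.
\begin{enumerate}
\item Does homotopy invariance hold for arbitrary foliations and arbitrary
leafwise homotopy equivalences?
\item Can the Baum--Connes assumption be removed?
\item What remains true when the monodromy groups have torsion?
\end{enumerate}

\noindent{\it We answer all three.} Throughout, leafwise homotopy equivalences
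preserve the orientations of the leaves and the transverse measures.

\begin{thmA}
Let $f:(V,\cF,\Lambda)\to(V',\cF',\Lambda')$ be a leafwise homotopy equivalence
of compact measured foliated spaces with oriented leaves of odd dimension. If
almost every leaf has torsion-free fundamental group, then
$$\rho^\Lambda(V,\cF)=\rho^{\Lambda'}(V',\cF').$$
\end{thmA}

A {\it normal subbundle} $\cN$ is a Borel choice of a normal subgroup
$\cN_L\subset\pi_1(L)$ for each leaf $L$. It determines a covering of each leaf,
and hence a measured eta invariant $\eta_\cN(V)$. We transport $\cN$ to $V'$ by
$f$. Theorem A is the case $\cN_L=1$, $\cN'_L=\pi_1(L)$ of the following result.

\begin{thmB}
Let $f:V\to V'$ be any leafwise homotopy equivalence of compact measured foliated
spaces with oriented leaves of odd dimension. Let $\cN\subset\cN'$ be normal
subbundles such that, for almost every leaf $L$, every element of finite order of
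$\cN'_L$ lies in $\cN_L$. Then
$$\eta_\cN(V)-\eta_{\cN'}(V)=\eta_\cN(V')-\eta_{\cN'}(V').$$
\end{thmB}

In particular, on every measured foliation the eta invariant of the leaves minus
that of the coverings defined by the subgroups generated by torsion is a leafwise
homotopy invariant.

\begin{corC}
The following are leafwise homotopy invariants.
\begin{enumerate}
\item The rho invariant of a foliated bundle $\tilde M\times_\Gamma T$, with $T$
metrizable and $\Gamma$ arbitrary, if almost all isotropy groups are torsion-free.
\item The eta invariant of the holonomy coverings minus that of the leaves, if
almost all holonomy groups are torsion-free.
\item Under the hypothesis of Theorem A, the difference of the eta invariants of
the leaves twisted by two leafwise flat hermitian bundles of equal rank.
\end{enumerate}
For a foliation with one leaf, Theorem A and (3) are the conjectures of Mathai and
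Weinberger.
\end{corC}

Several ingredients of the proof are borrowed. Doubling a complex with a homotopy
action into a self-dual complex is the $L$-theory transfer of Bartels and L\"uck
\cite{BL}. Non-unitary actions of exponential growth were brought into the subject
by Lafforgue \cite{La}. Our oscillators are a finite-dimensional version of the
Bott--Dirac operator of Higson and Kasparov \cite{HK}. The passage from eta
invariants to contractible complexes adapts \cite{HS,PS} and Ranicki's algebraic
surgery, and the relative trace comes from \cite{HR,BR2}. The identity behind
Lemma \ref{lem:gauss} is Duncan's \cite{Du}; it also underlies stochastic
localization \cite{El}.

The preprints \cite{O1,O2} prove the Bass conjecture for $\CC\Gamma$ and
$\ell^1\Gamma$, which is the counterpart of our problem for idempotents. The
principle that paths with bounded steps are too few to carry high-dimensional
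information should, as we understand it, be credited to that work. We use none of
its results. They do not apply to signatures, because the spectral projections of
an invertible self-adjoint element of $\ell^1\Gamma$ need not lie in
$\ell^1\Gamma$. The new ingredient here is Proposition \ref{prop:position},
together with the metric on the path complex that makes it usable.

\medskip
The paper is organized as follows. Section \ref{sec:traces} introduces the
groupoid, the relative trace and the relative signature. In Section \ref{sec:rho}
we write the difference of the two rho invariants as the relative signature of a
contractible complex. In Section \ref{sec:main} we state a vanishing theorem for
such signatures, deduce the results above, and sketch its proof. Section
\ref{sec:paths} constructs the path complexes, and Section \ref{sec:details}
gives the details of the proof.

\section{Measured foliations, kernels and traces}\label{sec:traces}

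\subsection{The discrete groupoid}

Let $(V,\cF)$ be a compact metrizable foliated space in the sense of \cite{MS}.
Its leaves are oriented, have odd dimension $p$, and carry a metric of class
$C^{\infty,0}$. The transverse measure $\Lambda$ is finite on compact
transversals. The leaves and all their coverings have uniformly bounded geometry.

Fix a finite regular atlas. Let $X$ be the disjoint union of its transversals,
with the finite measure $\nu$ induced by $\Lambda$. Let $\cG$ be the monodromy
groupoid reduced to $X$, with range $\rr$ and source $\sr$, and put
$\cG^x=\rr^{-1}(x)$. This is a discrete Borel groupoid preserving $\nu$. Its
isotropy groups are the fundamental groups of the leaves. The intersections of
plaques generate $\cG$ and define a word length $|\gamma|$. There is a constant
$\kappa$ with
\begin{equation}\label{eq:growth}
\#\{\gamma\in\cG^x:\ |\gamma|\le R\}\le e^{\kappa R}\qquad(R\ge1).
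\end{equation}

Let $Z_x$ be the universal covering of the leaf through $x$, based at $x$. Each
arrow $\gamma$ gives an isometry $Z_{\sr(\gamma)}\to Z_{\rr(\gamma)}$. Choose a
Borel partition of $V$ into sets $U_x$, possibly empty, with $U_x$ contained in the
plaque of $x$, and lift $U_x$ to $Z_x$. The sets $\gamma U_{\sr(\gamma)}$,
$\gamma\in\cG^x$, partition $Z_x$. Their distance to the base point is comparable
to $|\gamma|$, up to an additive constant.

Let $f:V\to V'$ be a leafwise homotopy equivalence with homotopy inverse $f'$.
After leafwise smoothing, both maps and both homotopies are of class
$C^{\infty,0}$. The map $f$ is bijective on the set of leaves and on their
fundamental groups. So $\cG$ also acts on the universal coverings $Z'_x$ of the
leaves through the points $f(x)$.

After the usual adjustment of one of the two homotopies, all these data lift to
$\cG$-equivariant maps $f:Z_x\to Z'_x$ and $f':Z'_x\to Z_x$ and to equivariant
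homotopies $f'f\simeq1$ and $ff'\simeq1$. The lifts have uniformly bounded
derivatives, and $f,f'$ are proper of degree $+1$. Put
$U'_x=f'^{-1}(U_x)\subset Z'_x$. These sets have the same properties as the $U_x$.

To say that $f$ preserves the transverse measures means that
$\Lambda'(f(Y))=\Lambda(Y)$ for every Borel transversal $Y$ on which $f$ is
injective. Integration over $V'$, against $\Lambda'$ and the leafwise volume, is
then integration over $U'_x$ followed by integration against $\nu$.

\subsection{Kernels and von Neumann algebras}

We use Borel Hilbert bundles $\cH=(\cH_x)_{x\in X}$. Each is a finite sum of
copies of $L^2(U_x;\Lambda^*)$ and $L^2(U'_x;\Lambda^*)$, tensored with an
auxiliary Hilbert bundle. A {\it kernel} is a Borel family of bounded operators
$a(\gamma):\cH_{\sr(\gamma)}\to\cH_{\rr(\gamma)}$. Kernels are multiplied by
convolution, and $a^*(\gamma)=a(\gamma^{-1})^*$. For $c\ge0$ put
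$$\|a\|_c=\sup_x\max\Big(\sum_{\rr(\gamma)=x}e^{c|\gamma|}\|a(\gamma)\|,\
\sum_{\sr(\gamma)=x}e^{c|\gamma|}\|a(\gamma)\|\Big).$$
These norms are submultiplicative.

A normal subbundle $\cN$ defines a quotient groupoid $\cG/\cN$. A kernel acts on
$\bigoplus_{[\gamma]\in(\cG/\cN)^x}\cH_{\sr(\gamma)}$, after summation over the
fibres of $\cG\to\cG/\cN$. By Schur's test its norm there is at most $\|a\|_0$. The
bounded equivariant families of operators on these spaces form a von Neumann
algebra $\mathcal M_\cN$. It has the normal semifinite trace
$$\tau_\cN(A)=\int_X\Tr A(x,x)\,d\nu(x),$$
where $A(x,x)$ is the diagonal block on $\cH_x$. For $\cN=1$ and for $\cN$ the full
isotropy, these are the monodromy and leafwise von Neumann algebras of \cite{BP}.

Fix $\cN\subset\cN'$. An {\it operator} is a pair $A=(A_\cN,A_{\cN'})$ in
$\mathcal M_\cN\oplus\mathcal M_{\cN'}$. Every kernel with $\|a\|_0<\infty$ defines
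one. Invertibility, functional calculus and the trace norm $\|\cdot\|_1$ refer to
this direct sum.

A kernel is {\it $r$-local} if its Schwartz kernel joins only points of the same
manifold, $Z_x$ or $Z'_x$, at distance at most $r$.

\begin{definition}
A kernel $a$ with $\|a\|_0<\infty$ is {\em tame}, with constants $(C,L,M)$, if
$\|a\|_0\le C$ and for every $r\in(0,1]$ one can write $a=a_r+k_r$, with $a_r$
$r$-local and
$$\|a_r\|_0\le C,\qquad
\sup_x\sum_{\gamma\in\cG^x}\|k_r(\gamma)\|_{\mathrm{tr}}\le Lr^{-M}.$$
\end{definition}

Then $\|k_r\|_1\le2\nu(X)Lr^{-M}$. Tameness is preserved if each $a(\gamma)$ is
tensored with a matrix of uniformly bounded size and norm. The constant $C$ is
multiplied by the bound on the norm. The constant $L$ is multiplied by the bounds
on the norm and the size.

\subsection{The relative trace and the relative signature}

Let $r_0\in(0,1]$ be smaller than the injectivity radii of all leaves. Cut $U_x$
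and $U'_x$ into a bounded number of Borel pieces of diameter less than $r_0$, and
let $\mathbf 1_i$ be the corresponding projections. Let $\fD$ be the algebra of
operators which, for every $r>0$, are the sum of an $r$-local kernel and a trace
class operator. For $A\in\fD$ put
$$\delta(A)=\int_X\sum_i\Tr\,\mathbf 1_i
\big(A_{\cN'}(x,x)-A_\cN(x,x)\big)\mathbf 1_i\,d\nu(x).$$
For a kernel this reads
\begin{equation}\label{eq:delta}
\delta(a)=\int_X\sum_i\Tr\sum_{g\in\cN'_x\setminus\cN_x}
\mathbf 1_i\,a(g)\,\mathbf 1_i\,d\nu(x).
\end{equation}
Every term vanishes if $a$ is $r_0$-local. On trace class operators
$\delta=\tau_{\cN'}-\tau_\cN$. So $\delta$ is well defined on $\fD$. Decomposing
two operators with $r=r_0/2$ shows that $\delta$ is a trace.

Let $\Ch_m$ be the Chebyshev polynomials. A smooth function on $[-1,1]$ has an
expansion $u=\sum\hat u_m\Ch_m$ with rapidly decreasing coefficients.

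\begin{lemma}\label{lem:cheb}
Let $Q=Q^*$ and $a$ be tame with constants $(1,L,M)$, and let $u$ be smooth. Then
$u(Q)\in\fD$ and
$$\delta(a\,u(Q))=\sum_m\hat u_m\,\delta(a\Ch_m(Q)),\qquad
|\delta(a\Ch_m(Q))|\le C'L(1+m)^{M+2},$$
where $C'$ depends only on $M$, $r_0$ and $\nu(X)$.
\end{lemma}

\begin{proof}
Let $Q,Q'$ be self-adjoint contractions. The three-term recurrence gives
$$\Ch_m(Q)-\Ch_m(Q')=\sum_{j<m}c_j\,U_{m-1-j}(Q)(Q-Q')\Ch_j(Q').$$
Here $c_0=1$, $c_j=2$ for $j>0$, and the $U_j$ are the Chebyshev polynomials of
the second kind, so $\|U_j(Q)\|\le j+1$. Hence
\begin{equation}\label{eq:lip}
\|\Ch_m(Q)-\Ch_m(Q')\|_1\le m^2\|Q-Q'\|_1 .
\end{equation}
Take $Q'=Q_{r/m}$, which we may assume self-adjoint. Then $\Ch_m(Q')$ is an
$r$-local contraction, and the difference has trace norm at most
$2\nu(X)Lm^{M+2}r^{-M}$. Sum over $m$ and decompose $a$ likewise.
\end{proof}

Let $S$ be a $0$-local self-adjoint involution. If $Q$ is tame, self-adjoint,
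invertible and commutes with $S$, we define its {\it relative signature}
$$\sig(Q)=\delta(S\sign Q).$$
This is defined by Lemma \ref{lem:cheb}, because $\sign$ agrees with a smooth
function near the spectrum of $Q$. It is additive under direct sums, and it
vanishes if $Q$ is $0$-local.

\begin{lemma}\label{lem:path}
The relative signature is constant along norm continuous paths of such operators.
\end{lemma}

\begin{proof}
By subdivision it suffices to treat a segment $Q_t$, which we rescale so that
$C=1$. Choose $u$ smooth and equal to $\sign$ near all the spectra. Since $\delta$
is a trace,
$\frac d{dt}\delta(S\Ch_m(Q_t))=\delta(S\dot Q_t\Ch_m'(Q_t))$. Lemma
\ref{lem:cheb} allows us to sum over $m$. This gives
$\frac d{dt}\sig(Q_t)=\delta(S\dot Q_t\,u'(Q_t))=0$.
\end{proof}

\section{Foliated rho invariants and contractible complexes}\label{sec:rho}

\subsection{Foliated eta and rho invariants}

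Let $D=d+d^*$ act on all $L^2$ forms. Let $\star$ be the Hodge operator, multiplied
in each degree by the phase that makes it the Clifford volume element. Then
$\star$ is a self-adjoint involution and, as $p$ is odd, $\star d\star=d^*$. Up to
a universal sign, the measured eta invariant of the odd signature operator is
$$\eta_\cN(V)=\frac1{\sqrt\pi}\int_0^\infty\tau_\cN(\star De^{-t^2D^2})\,dt .$$
The convergence of this integral is proved in \cite{Ra,Pe,BP}. We write
$\rho(V)=\eta_\cN(V)-\eta_{\cN'}(V)$, and we set $\sign0=0$.

We use the following consequence of finite propagation speed and bounded geometry
\cite{CGT}. If $u$ is a symbol, the Schwartz kernel of $u(D)$ is smooth off the
diagonal. At distance $r$, each of its derivatives is bounded by the $L^1$ norms
on $\{|s|\ge r/2\}$ of finitely many derivatives of $\hat u(s)$.

\begin{lemma}\label{lem:rho}
The operator $\sign D$ lies in $\fD$, and $\delta(\star\sign D)=-2\rho(V)$.
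\end{lemma}

\begin{proof}
For $s>0$ we have
$\sign D=\erf(sD)+\frac2{\sqrt\pi}\int_s^\infty De^{-t^2D^2}dt$, and the last term
is trace class. The Fourier transform of $\erf(s\,\cdot)$ is a constant times
$\xi^{-1}e^{-\xi^2/4s^2}$. Cutting it off at $|\xi|=r$ shows that
$\erf(sD)\in\fD$. It also shows that $\delta(\star\erf(sD))\to0$ as $s\to0$.
\end{proof}

\subsection{The complex of a leafwise homotopy equivalence}

\begin{definition}
A {\em self-dual complex} $(\cH,S,b)$ consists of a $0$-local self-adjoint
involution $S$ and a tame kernel $b$ with $b^2=0$ and $SbS=b^*$. The auxiliary
bundle in $\cH$ is required to have bounded finite rank. The complex is
{\em $c$-contractible} if $\|b\|_c<\infty$ and there is a kernel $h$ with
$\|h\|_c<\infty$ and $bh+hb=1$.
\end{definition}

In that case $b+b^*$ is invertible and commutes with $S$.

\begin{proposition}\label{prop:complex}
For every $c$ there is a $c$-contractible self-dual complex with
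$$\sig(b+b^*)=2\big(\rho(V')-\rho(V)\big).$$
\end{proposition}

We construct the complex here and compute its signature in the next subsection.

\paragraph{Homotopy equivalences.}
Call an equivariant family of operators {\it smoothing} if its Schwartz kernels
have uniformly bounded derivatives and bounded propagation. Between $Z_x$ and
$Z'_x$, propagation is measured by means of $f$.

Let $\varphi$ be an even Schwartz function with $\varphi(0)=1$ and $\hat\varphi$
compactly supported. Write $\varphi$ and $\varphi'$ for the corresponding functions
of $D$ on $Z$ and $Z'$. They are smoothing chain maps. We have
$1-\varphi=dh_0+h_0d$, where $h_0=d^*(1-\varphi(D))D^{-2}$ has order $-1$ and
bounded propagation. Likewise $1-\varphi'=dh'_0+h'_0d$.

The chain maps $f'^*\varphi$ and $f^*\varphi'$ are smoothing. If $I$ denotes
integration along the homotopy $f'f\simeq1$, then
$$f^*\varphi'f'^*\varphi-\varphi=dh_1+h_1d,\qquad
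h_1=I\varphi-f^*h_0'f'^*\varphi ,$$
and $h_1$ is smoothing. The same holds with $Z$ and $Z'$ interchanged.

\paragraph{Bounded differentials.}
Put $\psi=(1+t_0^2D^2)^{-1/2}$ with $t_0>0$, and conjugate all the above by the
operator equal to $\psi^{k-p/2}$ on $k$-forms. Then $d$ becomes $d\psi$, and $h_0$
becomes $h_0\psi^{-1}$. Both are bounded. The map $f'^*\varphi$ becomes a chain map
$j_2$, and $j_1=\varphi$ is unchanged.

Away from $0$, the Fourier transforms of the powers of $\psi$ and their derivatives
are $O(|s|^{-M}e^{-|s|/2t_0})$ for suitable $M$. So all the conjugated operators
have Schwartz kernels that are smooth off the diagonal. Their derivatives blow up
at most polynomially at the diagonal, and decay exponentially at a rate that tends
to infinity as $t_0\to0$. For $t_0$ small, all these operators therefore have
finite norm $\|\cdot\|_c$.

They are also tame. To see this, cut the leaves into Borel pieces of size
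comparable to $r$, using cubes in the charts, and let $a_r$ be the sum of the
blocks between neighbouring pieces. Each piece has a bounded number of neighbours,
so $\|a_r\|_0$ is bounded uniformly in $r$. The remaining blocks are controlled by
the kernel estimates.

Thus $j_1$ and $j_2$ are chain homotopy equivalences, for the differentials $d\psi$,
in the algebra of kernels with finite norm $\|\cdot\|_c$. Since $f'$ is proper of
degree $+1$, it preserves $\int\alpha\wedge\bar\beta$. The powers of $\psi$ in
complementary degrees cancel. Therefore
\begin{equation}\label{eq:isotropic}
j_2^*\star j_2=j_1^*\star j_1 .
\end{equation}

\paragraph{Algebraic surgery.}
Let $\Omega$ be the sum of the $L^2$ forms on $Z$ and on $Z'$, with
$b_\Omega=d\psi\oplus d\psi$ and $S_\Omega=\star\oplus(-\star)$. Let $\cH_1$ and
$\cH_3$ be two further copies of the $L^2$ forms on $Z$, and write $b_Z=d\psi$
there. Put $j=(j_1,j_2):\cH_1\to\Omega$. On $\cH=\cH_1\oplus\Omega\oplus\cH_3$ define
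$$b_\alpha=\begin{pmatrix}-b_Z&0&0\\ \alpha j&b_\Omega&0\\
0&\alpha j^*S_\Omega&-b_Z^*\end{pmatrix},\qquad
S=\begin{pmatrix}0&0&1\\0&S_\Omega&0\\1&0&0\end{pmatrix}.$$
Then $Sb_\alpha S=b_\alpha^*$. Also $b_\alpha^2=0$, because $j$ is a chain map and
$j^*S_\Omega j=0$ by \eqref{eq:isotropic}.

For $\alpha>0$, the forms on $Z'$ together with $\cH_3$ form a subcomplex. It is
the cone of the homotopy equivalence $-\alpha j_2^*\star$, and the quotient is the
cone of $\alpha j_1$. An extension of contractible complexes is contractible, so
$(\cH,S,b_\alpha)$ is $c$-contractible. We take $b=b_1$.

\subsection{The relative signature of this complex}

Write $B_\alpha=b_\alpha+b_\alpha^*=B_0+\alpha K$, where $K$ is trace class. By
Lemma \ref{lem:path}, $\sig(B_\alpha)$ is independent of $\alpha>0$. We let
$\alpha\to0$.

Let $\Pi$ be the projection onto $\ker B_0$, which consists of the harmonic forms.
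The maps $j_1$ and $j_2^*\star$ induce isomorphisms on reduced $L^2$ cohomology.
So the differential induced by $b_1-b_0$ on $\ran\Pi$ is exact, by the same
filtration as above. Hence $K_0=\Pi K\Pi$ is invertible on $\ran\Pi$. We claim that
\begin{equation}\label{eq:strong}
\sign B_\alpha\longrightarrow\sign B_0+\sign K_0\quad\text{strongly}.
\end{equation}
On $\ker\Pi$ this follows from the norm convergence $B_\alpha\to B_0$, since the
spectral measures of vectors in $\ker\Pi$ have no atom at $0$.

Now let $\xi\in\ran\Pi$ and $z\notin\RR$, and put $\xi'=(K_0-z)^{-1}\xi$. Choose
$\zeta$ such that $B_0\zeta+(1-\Pi)K\xi'$ is as small as we please. Then
$$(B_\alpha/\alpha-z)(\xi'+\alpha\zeta)
=\xi+\big(B_0\zeta+(1-\Pi)K\xi'\big)+O(\alpha).$$
Hence $(B_\alpha/\alpha-z)^{-1}\xi\to(K_0-z)^{-1}\xi$. As $K_0$ is invertible,
\eqref{eq:strong} follows.

Write $\sign=u+w$, with $u$ smooth and odd and $w$ supported near $0$. Let $v$ be a
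smooth function, equal to $1$ on the support of $w$ and supported in
$(-1/2t_0,1/2t_0)$. Then $v(B_0)$ is trace class, since it is a compactly supported
function of $D$. By \eqref{eq:lip}, $u(B_\alpha)-u(B_0)$ and $v(B_\alpha)-v(B_0)$
tend to $0$ in trace norm. By \eqref{eq:strong},
$w(B_\alpha)=w(B_\alpha)v(B_\alpha)$ then tends to $w(B_0)+\sign K_0$ in trace norm.
Therefore
$$\sig(B_1)=\delta(S\sign B_0)+\delta(S\sign K_0).$$

The involution $\operatorname{diag}(1,-1,1)$ commutes with $S$ and anticommutes
with $K_0$, so the last term vanishes. In the first term, $\cH_1\oplus\cH_3$
contributes nothing, since $S\sign B_0$ is off-diagonal there. On $\Omega$ we have
$\sign B_0=\sign D$. Lemma \ref{lem:rho} now completes the proof of Proposition
\ref{prop:complex}. \qed

\section{On the homotopy invariance of rho}\label{sec:main}

\begin{theorem}\label{thm:vanish}
Assume that $\cN'\setminus\cN$ contains no element of finite order, and let
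$c>12\kappa$. Then $\sig(b+b^*)=0$ for every $c$-contractible self-dual complex.
\end{theorem}

\begin{proof}[Proof of Theorems A and B and of Corollary C]
After discarding a null set of leaves, Theorem B follows from Theorem
\ref{thm:vanish} and Proposition \ref{prop:complex}. Theorem A is a special case.

Part (1) of Corollary C holds because the isotropy groups are the fundamental
groups of the leaves. For (2), take $\cN'$ to be the full isotropy and $\cN$ the
kernel of the holonomy representation. This kernel is preserved by $f$, which
induces local homeomorphisms of transversals \cite{BP}.

For (3), view a flat bundle as a unitary representation $\alpha$ of $\cG$, and
replace every kernel $a(\gamma)$ of Section \ref{sec:rho} by
$a(\gamma)\otimes\alpha(\gamma)$. We obtain Theorem A for the twisted operator. On
the universal coverings the twist only multiplies the eta invariant by the rank of
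$\alpha$. Subtracting the results for the two bundles gives (3).
\end{proof}

\noindent{\bf Sketch of the proof of Theorem \ref{thm:vanish}.}
Suppose first that $\cG$ had F{\o}lner functions $F_x\in\ell^2(\cG^x)$. We could
couple $b+b^*$ to a family of oscillators indexed by $\cG^x$, and move their centre
from $0$ to $F_x$ without changing the signature. Every non-zero point of
$\ell^2(\cG^x)$ is displaced by every element of infinite order. So the sum
\eqref{eq:delta} would vanish in the classical limit.

In general there are no F{\o}lner functions, and we proceed as follows.
\begin{itemize}
\item We replace the point $x$ by a finite contractible complex $K_x$ of paths
issuing from $x$. The groupoid acts on these complexes up to homotopy. The action
on $L^2$ forms is not unitary, but its norm, and the norms of the homotopies, do
not depend on the length of the paths (Proposition \ref{prop:forms}).
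\item A long path determines a unit vector in $\ell^2(\cG^x)$ which changes little
when one step is added. We arrange that its derivative along $K_x$ has small trace
norm (Proposition \ref{prop:position}).
\item We twist $b$ by the doubled de Rham complex of $K_x$. The exact contraction
$h$ shows that the twisted operator has a spectral gap which is independent of the
length of the paths (Proposition \ref{prop:gap}).
\item The oscillator argument then applies to the twisted operator (Proposition
\ref{prop:deform} and Subsection \ref{sub:end}).
\end{itemize}

\section{Complexes of paths}\label{sec:paths}

In this section $Y$ is a connected graph. We write $o\sim o'$ if the vertices $o$
and $o'$ are equal or adjacent. We assume that for each $o$ there are at most
$\Delta\ge2$ vertices $o'\sim o$. All constructions are natural under isomorphisms
of rooted graphs. Fix an even integer $\ell=2m\ge4$.

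\subsection{The cube complex}

A {\it path at $o$} is a sequence $(x_0,\tau_0)\cdots(x_k,\tau_k)$ of vertices and
durations such that:
\begin{itemize}
\item $x_0=o$, and consecutive vertices are adjacent;
\item $\tau_0\ge1$, $\tau_k=\infty$, and $\tau_j\in[0,\infty)$ for $j<k$;
\item if $\tau_j<1$, then $\tau_{j-1}\ge1$, $\tau_{j+1}\ge1$ and
$x_{j-1}\sim x_{j+1}$.
\end{itemize}
We think of the step function that stays at $x_j$ for time $\tau_j$. Its jump times
are $\theta_i=\tau_0+\dots+\tau_{i-1}$, for $1\le i\le k$. We identify paths by two
moves.
\begin{enumerate}
\item[(M1)] Delete a term with $\tau_j=0$. If $x_{j-1}=x_{j+1}$, fuse these two
terms and add their durations.
\item[(M2)] If $\lfloor\tau_0\rfloor+\dots+\lfloor\tau_j\rfloor\ge\ell$, replace
$\tau_j$ by $\infty$ and delete the later terms.
\end{enumerate}
Move (M1) does not change the step function and can only increase the sums in
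(M2). Hence every path has a unique reduced form. Neither move changes the step
function on $[0,\ell)$. A reduced path has $k\le2\ell$ and $\theta_k\le3\ell$.

Consider the reduced paths with given vertices in which each $\tau_j$, $j<k$, is
either a given positive integer or lies in a given interval $(n,n+1)$. They form an
open cube. These finitely many cubes are the cells of a CW complex $K_o$. The
attaching maps are given by reduction, and are piecewise affine.

For adjacent $o$ and $o'$, prefixing the term $(o,1)$ defines a map
$\iota_{oo'}:K_{o'}\to K_o$. Put $\iota_{oo}=1$. We use two homotopies, with
parameter $s\in[0,1]$:
\begin{enumerate}
\item[(H1)] $w\mapsto(o,1)(o',s)\,w$, where $w\in K_{o''}$, the vertex $o'$ is
adjacent to both $o$ and $o''$, and $o\sim o''$;
\item[(H2)] the self-homotopy of $K_o$ that adds $s$ to $\tau_0$.
\end{enumerate}
If $o\ne o''$, then (H1) joins $\iota_{oo'}\iota_{o'o''}$ to $\iota_{oo''}$. If
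$o=o''$, then (H1) followed by (H2) reversed does so. Applying (H2) $\ell$ times
contracts $K_o$ to a point.

\subsection{Square integrable forms}

A tangent vector $u$ to a cube changes the jump times at rates
$\dot\theta_1,\dots,\dot\theta_k$. We give it the Euclidean norm
\begin{equation}\label{eq:metric}
|u|^2=\min_{a\in\RR}\Big(a^2+\sum_{i=1}^k(\dot\theta_i-a)^2\Big).
\end{equation}
Thus shifting all jumps at once costs no more than shifting one of them.

A {\it form} on $K_o$ is a family $\omega=(\omega_e)$ of forms on the closed cubes
$e$, compatible with the attaching maps. Each $\omega_e$ is required to be piecewise
smooth with respect to some polyhedral subdivision of $e$. Put
$$\|\omega\|^2=\sum_e\int_e|\omega_e|^2 .$$
The sum runs over the cubes of all dimensions. The pointwise norm comes from
\eqref{eq:metric}, and the measure is Lebesgue measure in the free durations. Let
$C_o$ be the completion, and let $d$ be the closure of the exterior derivative. For
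$o\sim o'$ put $T_{oo'}=\iota_{o'o}^*:C_{o'}\to C_o$.

\begin{proposition}\label{prop:forms}
\begin{enumerate}
\item The maps $T_{oo'}$ are chain maps, $T_{oo}=1$, and $\|T_{oo'}\|\le4\Delta$.
\item If $o,o',o''$ are pairwise equal or adjacent, then
$$T_{oo'}T_{o'o''}-T_{oo''}=dH+Hd,$$
where $H$ is odd and $\|H\|$ is bounded in terms of $\Delta$ alone.
\item The operator $d+d^*$ on $C_o$ has compact resolvent, and its kernel consists
of the constant functions.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Prefixing a term adds a jump with $\dot\theta=0$. This replaces $a^2$ by $2a^2$
in \eqref{eq:metric}. The new quadratic form lies between the old one and its
double, and they agree on the hyperplane $\sum\dot\theta_i=0$. So the norms on all
exterior powers change by a factor at most $\sqrt2$.

The subsequent reduction only deletes jumps, so it does not increase
\eqref{eq:metric}. It sends each open cube onto an open cube by a coordinate
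projection. It deletes at most two terms, because two consecutive durations are
never both less than $1$. Hence at most $1+2\Delta+2\Delta^2\le5\Delta^2$ cubes have
the same image. Thus $\|T_{oo'}\|^2\le10\Delta^2$.

(2) The operator $H$ is integration along (H1), plus possibly integration along
(H2). The velocities of these homotopies are $\dot\theta=(0,1,\dots,1)$ and
$\dot\theta=(1,\dots,1)$. By \eqref{eq:metric} they have norm at most $\sqrt2$. For
fixed $s$, the norms on exterior powers are distorted by at most $\sqrt3$, as in (1).

For each cube $e$, Lebesgue measure on $e\times[0,1]$ is sent to a measure with
density at most $1$ on at most two open cubes. As in (1), each cube is reached from
$O(\Delta^2)$ cubes. The Cauchy--Schwarz inequality gives the bound.

(3) Here the constants may depend on $\ell$. An attaching map sends Lebesgue measure
on a face to a measure with bounded density on cubes of lower dimension. So
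$\omega\mapsto\omega|_{\partial e}$ is bounded in terms of the norms of $\omega$ on
those cubes.

Let $E\omega$ be the extension of $\omega|_{\partial e}$ to $e$, obtained by radial
pull-back and multiplication by a cutoff that vanishes near the centre. Both $E$ and
$dE-Ed$ are bounded. The map $\omega\mapsto(\omega_e-E\omega)_e$ is triangular with
respect to dimension. It is therefore a bounded isomorphism
$C_o\to\bigoplus_eL^2\Omega(e)$. It takes the forms on $K_o$ onto the families of
forms that vanish on the boundaries. It conjugates $d$ to $\bigoplus_ed_{\min}$ plus
a bounded operator. In particular $d$ is closable.

The complex $(L^2\Omega(e),d_{\min})$ is a tensor product of complexes on intervals,
so it has discrete spectrum. Discreteness is stable under bounded perturbations and
under isomorphisms of Hilbert complexes \cite{BrL}. Finally, the contraction of $K_o$
by (H2) gives a bounded homotopy from the identity to evaluation at a point. So the
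cohomology is spanned by the constant functions.
\end{proof}

\subsection{A Gaussian smoothing lemma}

\begin{lemma}\label{lem:gauss}
Let $\Sigma$ be a finite family of vectors in a real Hilbert space, with
$\log\#\Sigma\le C_0\ell$. There is a smooth map $\Phi$ from this space to the convex
hull of $\Sigma$ with the following property. If
$\dist(x,\Sigma)^2\le C_0/\ell$, then
$$\|\Phi(x)-x\|^2\le\frac{3C_0}{\log\ell},\qquad
\|d\Phi(x)\|_\HS^2\le\frac{3C_0\,\ell}{\log\ell}.$$
\end{lemma}

\begin{proof}
Let $\beta_t$ be standard Brownian motion in the span of $\Sigma$. Put
$$\mathcal Z_t=\sum_{\sigma\in\Sigma}
e^{\langle\sigma,\,tx+\beta_t\rangle-t\|\sigma\|^2/2},\qquad
\mathsf m_t=\frac1{\mathcal Z_t}\sum_{\sigma\in\Sigma}\sigma\,
e^{\langle\sigma,\,tx+\beta_t\rangle-t\|\sigma\|^2/2}.$$
By It\^o's formula,
$$d\log\mathcal Z_t=\tfrac12\big(\|x\|^2-\|\mathsf m_t-x\|^2\big)\,dt
+\langle\mathsf m_t,d\beta_t\rangle .$$
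We have $\mathcal Z_0=\#\Sigma$. If $\sigma_0\in\Sigma$ is nearest to $x$, then
$\EE\log\mathcal Z_t\ge\frac t2(\|x\|^2-\|x-\sigma_0\|^2)$. Writing
$e(t)=\EE\|\mathsf m_t-x\|^2$, we obtain
\begin{equation}\label{eq:risk}
\int_0^{\ell^2}e(t)\,dt\le2\log\#\Sigma+\ell^2\|x-\sigma_0\|^2\le3C_0\ell .
\end{equation}

Put $\Phi_t(x)=\EE\,\mathsf m_t$. Then $\|\Phi_t(x)-x\|^2\le e(t)$. Gaussian
integration by parts gives $d\Phi_t(x)=\EE[(\mathsf m_t-x)\otimes\beta_t]$. The
coordinates of $\beta_t/\sqrt t$ are orthonormal random variables, so Bessel's
inequality gives $\|d\Phi_t(x)\|_\HS^2\le t\,e(t)$. Define
$$\Phi=\frac1{\log\ell}\int_\ell^{\ell^2}\Phi_t\,\frac{dt}t .$$
Both estimates follow from Jensen's inequality and \eqref{eq:risk}.
\end{proof}

\subsection{The position of a path}

\begin{proposition}\label{prop:position}
Given $\Delta$ and $\varepsilon>0$, there are integers $\ell$ and $R_1$, and maps
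$F_o:K_o\to\ell^2(Y)$, smooth on each closed cube, such that:
\begin{enumerate}
\item each $F_o(w)$ is non-negative, is supported in the ball of radius $R_1$ about
$o$, and satisfies $\frac12\le\|F_o(w)\|\le1$;
\item $\|F_o\circ\iota_{oo'}-F_{o'}\|\le\varepsilon$ whenever $o\sim o'$;
\item at every point of every cube, the trace norm of $dF_o$ with respect to
\eqref{eq:metric} is at most $\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Here $C$ denotes constants that depend only on $\Delta$.

{\it Step 1: a map with bounded trace norm.}
Let $\zeta$ be a fixed smooth non-decreasing function, equal to $0$ on
$(-\infty,0]$ and to $1$ on $[1,\infty)$. For vertices $x_0,\dots,x_k$ of a path,
any $\theta\in\RR^k$, and $t\in\RR$, $v\in Y$, put
$$\bar d_t(v)=\dist(x_k,v)+\sum_{i=1}^k\zeta\Big(\frac{\theta_i-t}m\Big)
\big(\dist(x_{i-1},v)-\dist(x_i,v)\big).$$
When $\theta$ is the sequence of jump times, this is a weighted average of the
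distance from $v$ to the path over the time interval $[t,t+m]$.

Let $q_t$ be the probability measure on $Y$ proportional to
$(2\Delta)^{-\bar d_t}$. It exists because $|\bar d_t(v)-\dist(o,v)|\le k$. For the
same reason its tails are exponentially small, uniformly for $k\le2\ell$. Choose
$\phi$ smooth and supported in $[1,m]$, with $\|\phi\|_2=1$ and
$\|\phi'\|_2\le C/\ell$. Define a unit vector $G=G(\theta)\in\ell^2(Y)$ by
$$G(v)=\Big(\int\phi(t)^2q_t(v)\,dt\Big)^{1/2}.$$
For a path, $G$ depends only on the step function on $[0,\ell)$. So $G$ is defined
on $K_o$.

Write $\partial_i=\partial/\partial\theta_i$. We have
$|\partial_i\bar d_t|\le C/\ell$ and $|\partial_i^2\bar d_t|\le C/\ell^2$. Hence
$|\partial_iG(v)|\le CG(v)/\ell$ and $|\partial_i^2G(v)|\le CG(v)/\ell^2$, so that
\begin{equation}\label{eq:dG}
\|\partial_iG\|\le C/\ell,\qquad\|\partial_i^2G\|\le C/\ell^2 .
\end{equation}

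Adding $s$ to every $\theta_i$ has the same effect as replacing $\phi$ by
$\phi(\cdot+s)$. By the triangle inequality in $L^2(q_t(v)\,dt)$, this changes $G$
by at most $\|\phi(\cdot+s)-\phi\|_2\le C|s|/\ell$. In particular
$\|\sum_i\partial_iG\|\le C/\ell$. Prefixing $(o,1)$ adds $1$ to every jump time,
and creates a new jump that is invisible for $t\ge1$. Therefore
\begin{equation}\label{eq:shift}
\|G\circ\iota_{oo'}-G\|\le C/\ell .
\end{equation}
By \eqref{eq:metric} and \eqref{eq:dG}, on every cube
\begin{equation}\label{eq:HS}
\|dG\|_\HS^2\le\Big\|\sum_i\partial_iG\Big\|^2+\sum_i\|\partial_iG\|^2\le C/\ell .
\end{equation}

{\it Step 2: a small set of approximate values.}
Take a reduced path at $o$, and round each $\theta_i$ up or down to an integer
$\theta'_i$. The number of pairs (vertex sequence, $\theta'$) that can arise is at
most
$$\sum_{k\le2\ell}(2\Delta)^k\binom{3\ell+k}k\le e^{C\ell}.$$

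Now round independently at random, with $\EE\theta'_i=\theta_i$. By the
Efron--Stein inequality and \eqref{eq:dG}, the variance of $G(\theta')$ is at most
$C/\ell$. Replacing one coordinate at a time and using Taylor's formula gives
$\|\EE G(\theta')-G(\theta)\|\le C/\ell$. So some rounding satisfies
$\|G(\theta')-G(\theta)\|^2\le C/\ell$.

Choose $R_1$ so that restricting any $G(\theta')$ to the ball of radius $R_1$ about
$o$ changes it by at most $1/\ell$. Let $\Sigma_o$ be the family of all these
restricted vectors. Then $\log\#\Sigma_o\le C\ell$ and
$\dist(G(w),\Sigma_o)^2\le C/\ell$ for all $w\in K_o$.

{\it Step 3.}
Let $\Phi_o$ be the map given by Lemma \ref{lem:gauss} for $\Sigma_o$, and put
$F_o=\Phi_o\circ G$. Its values lie in the convex hull of $\Sigma_o$, and
$\|F_o-G\|^2\le C/\log\ell$. With \eqref{eq:shift}, this gives (1) and (2) for large
$\ell$. By \eqref{eq:HS}, the trace norm of $dF_o$ is at most
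$$\|d\Phi_o\|_\HS\,\|dG\|_\HS\le C/\sqrt{\log\ell}.$$
This gives (3).
\end{proof}

\begin{remark}
No compatibility between $\Phi_o$ and $\Phi_{o'}$ is needed. Property (2) follows
only from the fact that $F_o$ and $F_{o'}$ are both uniformly close to $G$.
\end{remark}

\section{Proof of the vanishing theorem: details}\label{sec:details}

Let $(\cH,S,b)$ and $h$ be as in Theorem \ref{thm:vanish}, and put $B=b+b^*$. The
parameters will be chosen in the order
$$R,\quad\lambda,\quad(\varepsilon,\ell,R_1),\quad\mu,\quad\vartheta,\quad R_2,
\quad E,\quad n .$$

\subsection{The transfer}

Let $b_R$ and $h_R$ be the restrictions of $b$ and $h$ to $|\gamma|\le R$, and put
$B_R=b_R+b_R^*$. Then $b_R$ is tame, $Sb_RS=b_R^*$, and
\begin{equation}\label{eq:tails}
\|b_R^2\|_0+\|b_Rh_R+h_Rb_R-1\|_0+\|B-B_R\|_0=O(e^{-cR}).
\end{equation}

Make $\cG^x$ into a graph by joining distinct $\gamma,\gamma'$ when
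$|\gamma^{-1}\gamma'|\le2R$, and root it at the unit. From now on, distances in
$\cG^x$ refer to this graph. By \eqref{eq:growth} we may take
$\Delta=e^{2\kappa R}$. Left multiplication by $\gamma$ identifies $\cG^{\sr(\gamma)}$
with the graph $\cG^{\rr(\gamma)}$ rooted at $\gamma$.

For any $\ell$, Section \ref{sec:paths} thus provides Borel families $K_x$ and $C_x$,
and maps $T_\gamma:C_{\sr(\gamma)}\to C_{\rr(\gamma)}$ for $|\gamma|\le2R$. The
Hilbert complexes $C_x$ fall into finitely many isomorphism types.

Let $W_x=C_x\otimes C_x$ be the graded tensor product, with parity operator $\pp$.
Let $J$ be the graded flip. Put
$$\partial=d\otimes1+1\otimes d^*,\qquad\cD=\partial+\partial^*,\qquad
T^W_\gamma=T_\gamma\otimes(T_{\gamma^{-1}})^* .$$
Then $\cD$ has compact resolvent, and its kernel is spanned by $1\otimes1$. The
operator $J$ is a self-adjoint involution commuting with $\pp$, and
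\begin{equation}\label{eq:J}
J\partial J=\partial^*,\qquad JT^W_\gamma J=(T^W_{\gamma^{-1}})^* .
\end{equation}
By Proposition \ref{prop:forms}, the $T^W_\gamma$ commute with $\partial$ and have
norm at most $16e^{4\kappa R}$. For $|\gamma|,|\gamma'|\le R$, the difference
$T^W_\gamma T^W_{\gamma'}-T^W_{\gamma\gamma'}$ is null-homotopic, by a homotopy
whose norm is bounded independently of $\ell$.

For a kernel $a$ supported in $|\gamma|\le2R$, put
$a^T(\gamma)=a(\gamma)\otimes T^W_\gamma$. On $\cH\otimes W$ define
$$D_T=\pp\,b_R^T+(\pp\,b_R^T)^*,\qquad\bD_\lambda=\lambda\cD+D_T .$$
By \eqref{eq:J}, $\bD_\lambda$ commutes with $S\otimes J$. This is the involution
used for relative signatures from now on.

\begin{proposition}\label{prop:gap}
For $R$ large there are $g_0\in(0,\frac18]$ and $\lambda_0\ge1$, both independent of
$\ell$, such that
$$\|\bD_\lambda\xi\|\ge g_0\|\xi\|\qquad\text{for all }\lambda\ge\lambda_0 .$$
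The same bound holds after tensoring with any unitary representation of $\cG$.
\end{proposition}

\begin{proof}
Put $\beta_0=1+16e^{4\kappa R}\|h\|_0$, so that $\|h_R^T\|_0\le\beta_0-1$. Since
$c>12\kappa$, by \eqref{eq:tails} we can choose $R$ such that
$$\|(b_R^2)^T\|_0+\|(b_Rh_R+h_Rb_R-1)^T\|_0\le\frac1{100\beta_0^2}.$$
There are odd kernels $H_1,H_2$, bounded independently of $\ell$, such that
\begin{align*}
(b_R^T)^2&=(b_R^2)^T+\partial H_1+H_1\partial,\\
b_R^Th_R^T+h_R^Tb_R^T&=(b_Rh_R+h_Rb_R)^T+\partial H_2+H_2\partial .
\end{align*}
Put
$$b'=\lambda\partial+\pp\,b_R^T-\lambda^{-1}H_1,\qquad
h'=\pp\,h_R^T-\lambda^{-1}H_2 .$$
All the bounded operators here preserve the domain of $\partial$, and $\pp$
anticommutes with $\partial$. Therefore
$$b'^2=(b_R^2)^T+O(\lambda^{-1}),\qquad
b'h'+h'b'=(b_Rh_R+h_Rb_R)^T+O(\lambda^{-1}),$$
uniformly in $\ell$. For large $\lambda$ we get
$$\|h'\|\le\beta_0,\qquad\|b'^2\|\le\frac1{50\beta_0^2},\qquad
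\|b'h'+h'b'-1\|\le\frac12 .$$

Let $\xi$ be in the domain of $\cD$. Pairing $(b'h'+h'b')\xi$ with $\xi$ gives
$\|b'\xi\|+\|b'^*\xi\|\ge\|\xi\|/(2\beta_0)$. Hence
$$\|(b'+b'^*)\xi\|^2=\|b'\xi\|^2+\|b'^*\xi\|^2
+2\operatorname{Re}\langle b'^2\xi,\xi\rangle\ge\frac{\|\xi\|^2}{12\beta_0^2}.$$
Since $\bD_\lambda-(b'+b'^*)=O(\lambda^{-1})$, we can take $g_0=1/(8\beta_0)$. All
the estimates came from the norm $\|\cdot\|_0$, which is unchanged by a unitary
twist.
\end{proof}

Fix $R$ as in the proposition, and so large that the segment from $B$ to $B_R$
consists of invertible operators. Then
\begin{equation}\label{eq:step1}
\sig(B)=\sig(B_R).
\end{equation}
Fix $\lambda=\lambda_0$ and write $\bD=\bD_\lambda$. Let $a_0$ be a bound for
$\|D_T\|_0$ that is independent of $\ell$.

\subsection{The oscillators}

Let $n\ge1$. Let $I$ be the Hilbert space with orthonormal basis
$e_0,\dots,e_{2n}$, where $e_j$ has parity $(-1)^j$ and {\it position} $y_j=j/n$.
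Choose a smooth function $\alpha$ such that $\alpha(t)=0$ for $t\le0$,
$0\le\alpha'\le1$, and $\alpha(t)\ge t-1/n$.

For $z\le2$, let $A(z)$ be the odd self-adjoint operator on $I$ whose only non-zero
entries are, for $j$ odd,
$$\langle A(z)e_j,e_{j+1}\rangle=\alpha(y_j-z),\qquad
\langle A(z)e_j,e_{j-1}\rangle=\alpha(z-y_j),$$
and their transposes. Each basis vector is coupled to at most one other. So $A(z)^2$
is diagonal and $\|A'(z)\|\le1$. Writing $z_+=\max(z,0)$, we have
\begin{equation}\label{eq:osc}
\|A(z)e_j\|\ge|y_j-z_+|-2/n .
\end{equation}
Moreover, for $\mu>0$,
\begin{equation}\label{eq:vac}
A(-\mu)e_0=0,\qquad\|A(-\mu)e_j\|\ge\mu\quad(j\ge1).
\end{equation}

Let $\cO_x$ be the graded tensor product of copies of $I$ indexed by $v\in\cG^x$,
restricted with respect to $e_0$. Let $\qq$ be its parity operator. The standard
basis of $\cO_x$ is indexed by finitely supported functions $y:\cG^x\to[0,2]$ with
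values in $\frac1n\mathbb Z$. The groupoid acts unitarily on $\cO$ by permuting the
factors. We tensor $\bD$ with this representation and keep the same notation.

Write $A_v(z)$ for $A(z)$ acting in the factor $v$. Odd operators in different factors
anticommute. Hence, for real $u_v$ and $z_v,z_v'\le2$,
\begin{equation}\label{eq:clifford}
\Big\|\sum_vu_vA_v'(z_v)\Big\|\le\|u\|_2,\qquad
\Big\|\sum_v\big(A_v(z_v)-A_v(z'_v)\big)\Big\|\le\|z-z'\|_2 .
\end{equation}

Let $\varepsilon>0$, to be fixed shortly, and take $\ell$, $R_1$ and $F_x$ from
Proposition \ref{prop:position}. On $K_x\times K_x$ put
$\mathbf F(w,w')=F_x(w)+F_x(w')$. Choose $\mu>0$ with $\mu\Delta^{R_1/2}\le1/16$. For
$\vartheta\in(0,1)$ and $v\in\cG^x$ put
$$\varpi_v=\exp\big(\vartheta\,(\dist(x,v)-R_1-1)_+\big).$$
For $s\in[0,1]$, consider the multiplication operator
$$\mathbf A_s=\sum_{v\in\cG^x}\varpi_v\,A_v(s\mathbf F_v-\mu)$$
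on $W_x\otimes\cO_x$, where $\mathbf F_v$ is the coordinate of $\mathbf F$ at $v$. It
commutes with $J$ and anticommutes with $\qq$. Its square is the sum of the squares of
its terms. On each basis vector of $\cO_x$ the sum is finite, by \eqref{eq:vac}.

\begin{lemma}\label{lem:comm}
There is a constant $C_1$, depending only on $\lambda$ and $a_0$, such that
$$\|[\lambda\cD,\mathbf A_s]\xi\|+\|[D_T,\mathbf A_s]\xi\|
\le C_1\big(s\varepsilon\|\xi\|+\vartheta\|\mathbf A_s\xi\|\big).$$
\end{lemma}

\begin{proof}
Multiplication by a smooth function of $F_x(w)$ and $F_x(w')$ preserves the domain of
$\cD$, and the commutator is computed pointwise. At a given point, write the singular
value decomposition $dF_x=\sum_i\sigma_i\,\omega_i\otimes u_i$, with unit covectors
$\omega_i$ and unit vectors $u_i$. Then
$$[d\otimes1,\mathbf A_s]=s\sum_i\sigma_i\,(\omega_i\wedge)\otimes
\sum_vu_{i,v}\,A'_v(s\mathbf F_v-\mu).$$
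By \eqref{eq:clifford} its norm is at most $s\sum\sigma_i\le s\varepsilon$. The other
three terms of $\cD$ are treated in the same way.

The operator $D_T$ joins equal or adjacent roots $o$ and $o'$. Consider first the
factors $v$ with $\varpi_v=1$ for both roots. They include all $v$ at which $F_o$ or
$F_{o'}$ is non-zero. A pull-back intertwines multiplication by a function with
multiplication by the pulled-back function, and the adjoint relation holds for its
adjoint. We apply this to the two tensor factors of $T^W$ in turn. By Proposition
\ref{prop:position}(2) and \eqref{eq:clifford}, the contribution is
$O(a_0s\varepsilon)\|\xi\|$.

On the remaining factors $\mathbf F_v=0$ for both roots, and the two weights differ
by a factor at most $e^\vartheta$. Since the $A_v$ anticommute, Schur's test bounds
this contribution by $O(a_0\vartheta)\|\mathbf A_s\xi\|$.
\end{proof}

We now fix $\varepsilon$ such that $C_1\varepsilon\le g_0^2/40$. This fixes $\ell$ and
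$R_1$, and we fix $\mu$. Choose $\vartheta$ with
$C_1\vartheta\le\min(\mu/2,\,g_0/20)$. Then choose $R_2>R_1+1$ such that
$\mu\,e^{\vartheta(R_2-R_1-1)}\ge a_0$.

Let $P$ be the projection onto the span of the basis vectors $y$ supported in the ball
of radius $R_2$ about the root. This ball has at most $N=\Delta^{R_2}$ elements, so the
rank of $P$ is at most $(2n+1)^N$. The operator $\mathbf A_s$ preserves $\ran P$, and
its norm there is bounded independently of $n$.

The operator $D_T$ takes a basis vector out of $\ran P$ only if $y$ is non-zero at
distance exactly $R_2$ from the root. By \eqref{eq:vac} and the choice of $R_2$,
\begin{equation}\label{eq:leak}
\|(1-P)D_T\xi\|\le\|\mathbf A_s\xi\|\qquad(\xi\in\ran P).
\end{equation}

\subsection{The deformation}

Let $\chi$ be a function of $\|y\|_2$ with values in $[0,1]$, acting diagonally on
$\cO$. It commutes with $\cD$, $D_T$ and $P$. On $\ran P$ put
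$$Q_{s,\chi}=P(\lambda\cD+\chi D_T)\,\qq+\mathbf A_s .$$
This operator is self-adjoint and commutes with $S\otimes J$. Let $\chi_1$ be the
continuous function which is $0$ for $\|y\|_2\le\frac18$, is $1$ for
$\|y\|_2\ge\frac14$, and is affine in between. Put $\chi_u=1-u+u\chi_1$.

\begin{proposition}\label{prop:deform}
For all large $n$:
\begin{enumerate}
\item $\|Q\xi\|\ge\frac14g_0\|\xi\|$ for $Q=Q_{s,1}$ and for $Q=Q_{1,\chi_u}$, where
$s,u\in[0,1]$;
\item $\|Q_{0,\chi}\xi\|\ge\frac12\mu\|\xi\|$ if $\chi\in[0,1]$ is constant and $\xi$ is
orthogonal to the sector $y=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\bD^\chi=\lambda\cD+\chi D_T$. For $\xi\in\ran P$,
$$\|Q_{s,\chi}\xi\|^2=\Theta+\langle\qq[\bD^\chi,\mathbf A_s]\xi,\xi\rangle,\qquad
\Theta=\|P\bD^\chi\xi\|^2+\|\mathbf A_s\xi\|^2 .$$
Each $A_v$ changes $y$ by $1/n$ in a single coordinate. So $[\chi_u,\mathbf A_s]$ has
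norm $O(1/n)$ on $\ran P$. By Lemma \ref{lem:comm}, the last term above is bounded in
absolute value by
\begin{equation}\label{eq:cross}
\big(C_1s\varepsilon+C_2/n\big)\|\xi\|^2+C_1\vartheta\|\mathbf A_s\xi\|\,\|\xi\| .
\end{equation}
Here $C_2$ is independent of $n$, and $C_2=0$ if $\chi$ is constant.

(1) Let $\mathbf e$ be the projection onto the basis vectors with $\chi=1$. It commutes
with $\bD^\chi$, $P$ and $\mathbf A_s^2$. By Proposition \ref{prop:gap} and
\eqref{eq:leak},
$$g_0\|\mathbf e\xi\|\le\|\bD\mathbf e\xi\|\le\|P\bD^\chi\xi\|+\|\mathbf A_s\xi\| .$$
If $\mathbf e\ne1$, then $s=1$, and $\|y\|_2<\frac14$ on the range of $1-\mathbf e$. By
\eqref{eq:osc}, on that range and for large $n$,
$$|\mathbf A_1|\ge\|(\mathbf F-\mu)_+\|_2-\|y\|_2-\frac{2\sqrt N}n
\ge\frac12-\frac1{16}-\frac14-\frac{2\sqrt N}n\ge\frac18 .$$
So $\|(1-\mathbf e)\xi\|\le8\|\mathbf A_s\xi\|$ in all cases. As $g_0\le\frac18$, we get
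$$g_0\|\xi\|\le\|P\bD^\chi\xi\|+2\|\mathbf A_s\xi\| ,$$
and hence $\Theta\ge g_0^2\|\xi\|^2/5$. By the choice of $\varepsilon$ and $\vartheta$,
the quantity \eqref{eq:cross} is at most $\Theta/2$ for large $n$. This proves (1).

(2) Here $\|\mathbf A_0\xi\|\ge\mu\|\xi\|$ by \eqref{eq:vac}. So \eqref{eq:cross} is at
most $\frac12\|\mathbf A_0\xi\|^2$.
\end{proof}

\subsection{Reduction to finite rank}

\begin{lemma}\label{lem:compress}
Let $Q=Q_0+K$ with $Q_0$ self-adjoint and $K$ bounded, and suppose
$\|Q\xi\|\ge g\|\xi\|$. Let $\Pi$ be a projection commuting with $Q_0$, such that
$|Q_0|\ge E$ on $\ker\Pi$. Then $\|\Pi Q\xi\|\ge(g-\|K\|^2/E)\|\xi\|$ for
$\xi\in\ran\Pi$.
\end{lemma}

\begin{proof}
Put $\xi'=-Q_0^{-1}(1-\Pi)K\xi\in\ker\Pi$. Then $Q(\xi+\xi')=\Pi Q\xi+K\xi'$, and
$\|\xi+\xi'\|\ge\|\xi\|$.
\end{proof}

Let $\Pi$ be the spectral projection of $\cD$ for the interval $[-E,E]$. It has
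uniformly bounded finite rank and commutes with $J$. We write $\hat Q=\Pi Q\Pi$, acting
on $\ran\Pi$.

In Propositions \ref{prop:gap} and \ref{prop:deform}, the bounded parts of the operators
have norms bounded independently of $n$. So we can fix $E$, independent of $n$, such
that compression by $\Pi$ at most halves all the lower bounds in those propositions. The
compressed operators are tame, and Lemma \ref{lem:path} applies to them.

\begin{lemma}\label{lem:same}
For all large $n$ we have $\sig(B)=\sig(\hat Q_{1,\chi_1})$.
\end{lemma}

\begin{proof}
We first work without the oscillators. The operators $\hat\bD_{\lambda'}$ are invertible
for all $\lambda'\ge\lambda$, so $\sig(\hat\bD_{\lambda'})$ does not depend on
$\lambda'$. Let $\Pi_0$ be the projection onto $\ker\cD=\CC(1\otimes1)$, on which
$J=\pp=1$. Let $n_x$ be the norm of the constant function $1\in C_x$.

Since $T_\gamma1=1$, the compressions of $T_\gamma$ and $(T_{\gamma^{-1}})^*$ to the
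normalized constant functions are $n_{\rr(\gamma)}/n_{\sr(\gamma)}$ and
$n_{\sr(\gamma)}/n_{\rr(\gamma)}$. Their product is $1$. Hence $\Pi_0D_T\Pi_0=B_R$, which
is invertible.

The non-zero spectrum of $\cD$ is bounded away from $0$, uniformly in $x$. For large
$\lambda'$, taking Schur complements shows that the segment from $\hat\bD_{\lambda'}$ to
$\lambda'\hat\cD+\Pi_0D_T\Pi_0$ consists of invertible operators. The end point is the
direct sum of $B_R$ and a $0$-local operator. With \eqref{eq:step1}, this gives
$\sig(\hat\bD)=\sig(B)$.

Next, $\hat Q_{0,1}$ preserves the sector $y=0$, where it equals $\hat\bD$. On the
orthogonal complement, Proposition \ref{prop:deform}(2) deforms it to $\hat Q_{0,0}$,
which is $0$-local. So $\sig(\hat Q_{0,1})=\sig(B)$. Finally, follow the path
$\hat Q_{s,1}$ and then the path $\hat Q_{1,\chi_u}$, using Proposition
\ref{prop:deform}(1).
\end{proof}

\subsection{The classical limit}\label{sub:end}

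Let $Q$ be $\hat Q_{1,\chi_1}$ divided by a constant independent of $n$, chosen so that
$Q$ is tame with constants $(1,L_n,M)$. Then $M$ is independent of $n$, and
$L_n=O(n^N)$. The spectral gap of $Q$ is bounded below independently of $n$.

\begin{lemma}\label{lem:loops}
If $m<n/(16\sqrt N)$, then $\delta\big((S\otimes J)\Ch_m(Q)\big)=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:delta}, it is enough to prove the following. For
$g\in\cN'_x\setminus\cN_x$ and $k\le m$, the block $Q^k(g)$ has zero diagonal entries
with respect to the basis $y$ of $\cO_x$.

Such an entry is a sum over products $\gamma_1\cdots\gamma_k=g$. Use these arrows to
identify all the oscillator spaces with $\cO_x$. A non-zero term is then a sequence of
basis vectors leading from the translate $g\cdot y$ to $y$. Each factor changes the basis
vector by at most $1/n$ in $\ell^1$ norm. Hence
$$\|g\cdot y-y\|_1\le m/n .$$

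Since $g$ is not a unit, some $\gamma_i$ is not a unit. That factor comes from
$\chi_1D_T$, so the basis vector at that stage has $\ell^2$ norm at least $\frac18$.
Therefore $\|y\|_2\ge\frac18-m/n\ge\frac1{16}$. As $y$ has at most $N$ non-zero
coordinates, some coordinate $y_v$ is at least $1/(16\sqrt N)$.

By hypothesis $g$ has infinite order, and it acts freely on $\cG^x$. So $y$ vanishes
somewhere on the orbit $\{g^iv\}$. Summing the differences along this orbit gives
$\|g\cdot y-y\|_1\ge1/(16\sqrt N)$. This contradicts the previous bound.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:vanish}]
Choose a smooth function $u$, independent of $n$, equal to $\sign$ on the spectrum of
$Q$. By Lemmas \ref{lem:same}, \ref{lem:cheb} and \ref{lem:loops},
$$|\sig(B)|=|\sig(Q)|\le
C'L_n\sum_{m\ge n/(16\sqrt N)}|\hat u_m|\,(1+m)^{M+2}.$$
The coefficients $\hat u_m$ decrease faster than any power of $m$, while $L_n=O(n^N)$.
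So the right hand side tends to $0$ as $n\to\infty$. Hence $\sig(B)=0$.
\end{proof}

\begin{remark}
The hypothesis on torsion is used only in the last paragraph of the proof of Lemma
\ref{lem:loops}. By \cite{CW}, it cannot be removed. It is also essential to our argument
that the contraction decays at the rate $c>12\kappa$. A homotopy equivalence provides
this, whereas a mere spectral gap does not. For that reason we make no claim here about
the spin Dirac operator of a metric of positive scalar curvature.
\end{remark}

\end{document}
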